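\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{exm}[equation]{Example}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\fP}{\mathfrak P}
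\newcommand{\wt}{\widetilde}\newcommand{\rig}{\mathrm{rig}}\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cone}{cone}\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Berthelot's conjecture for stacks over arbitrary bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Berthelot's conjecture, with arbitrary overconvergent isocrystals as coefficients, over every noetherian base and for a class of smooth Artin stacks which need not be proper. The class contains the proper stacks, the stacks with affine diagonal and a proper good moduli space, and the quotient stacks of projective geometric invariant theory. Frames are required to be $\Q$-algebras, and we show that this cannot be dropped.
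\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rigid cohomology was introduced by Berthelot \cite{Ber86} as a $p$-adic cohomology for varieties over a field of characteristic $p$. Its local systems are the overconvergent isocrystals, and a basic test for any notion of local system is stability under direct image along smooth and proper maps.

The scope of the theory has since been widened in two ways. Lazda--P\'al \cite{LP} and then Le Stum \cite{LS22} enlarged the base, which may now be any locally noetherian scheme, of any characteristic. Zureick-Brown \cite{ZB} extended the theory to algebraic stacks (see also \cite{Notes} for Deligne--Mumford stacks). For stacks, properness is a very restrictive hypothesis. The stack of semistable bundles on a curve, for instance, is not even separated: only its moduli space is proper.

\subsection{The conjecture}

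Let $K$ be a complete non-archimedean field of characteristic zero with residue field $k$ of characteristic $p$. Let $f\colon X\to S$ be a smooth and proper morphism of $k$-varieties and $E$ an overconvergent isocrystal on $X$. To each frame $(T,\overline T,\fP)$ over $S$ one attaches, by taking de Rham cohomology of tubes, the $j^\dagger\cO$-modules
\[
R^qf_{\rig*}(X/(T,\overline T,\fP),E).
\]
The conjecture (\cite[(4.3)]{Ber86}, and \cite{Tsu} for coefficients) predicts that they are the realizations of an overconvergent isocrystal on $S$, which has a Frobenius structure if $E$ has one.

The liftable case is due to Berthelot and Tsuzuki. Variants proved by Shiho, Caro and Lazda are surveyed in \cite{Laz}. Ertl and Vezzani \cite{EV} proved the conjecture for constant $E$, with $k$ perfect and $K=W(k)[1/p]$. The strongest result known to us is due to Qin \cite{Qin}, who allows any $E$, any $k$ and any discretely valued $K$. He also reports an independent proof by D'Addezio. All these results concern proper morphisms of schemes of finite type over a field of characteristic $p$.

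\subsection{The main result}

We allow the following morphisms. All stacks are algebraic and finitely presented over their base.

\begin{dfn}\label{semiproper}
Let $S$ be a noetherian scheme. A morphism from a stack $X$ to $S$ is \emph{semiproper} if it factors as $X\to X_0\to M\to S$, where $X\to X_0$ is proper, $M$ is a proper algebraic space over $S$, and $M$ has an \'etale cover by schemes $\Spec R$ over which
\[
X_0\cong[\Spec C/\GL_n],\qquad C\text{ of finite type over }R,\quad C^{\GL_n}\text{ finite over }R.
\]
\end{dfn}

Proper morphisms are semiproper. So is any stack with affine diagonal and a good moduli space proper over $S$, because such a stack has the required local form by \cite[Theorem 6.1]{AHR}. For a reductive group scheme $G$, in any characteristic, so are $[Y/G]$ with $Y$ proper and $[Y^{\mathrm{ss}}/G]$ with $Y$ projective. The latter includes the stack of semistable bundles of given rank and degree on a family of smooth projective curves.

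For us a \emph{frame} over $S$ is a dagger algebra $D$, over a Tate ring subject to the usual finiteness conditions, with a map from the spectrum of its reduction $\wt D$ to $S$. It is a \emph{$\Q$-frame} if $\Q\subset D$. We prove the following (Corollaries \ref{main} and \ref{classical}).

\begin{thm*}
Let $S$ be any noetherian scheme, let $f\colon X\to S$ be a smooth semiproper morphism from an algebraic stack, and let $E$ be an overconvergent isocrystal on $X$. As $D$ ranges over the $\Q$-frames over $S$, the modules
\[
H^q_{\rig}(X/D,E)
\]
are finite projective and commute with arbitrary base change. They therefore form an overconvergent isocrystal $R^qf_{\rig*}E$ on $S$. In characteristic $p$, it is an $F$-isocrystal whenever $E$ is one. If $S$ is a $k$-variety, its realizations are the modules $R^qf_{\rig*}(X/(T,\overline T,\fP),E)$.
\end{thm*}

This contains the main theorem of \cite{EV} and Qin's theorem on Berthelot's conjecture, and the proof uses neither. It goes beyond them already over a finite field, since $X$ may be a non-separated stack with stabilizers of positive dimension. In addition, $S$ may have mixed characteristic or be a power series ring, and $K$ need not be discretely valued. Appendix \ref{app} shows that the restriction to $\Q$-frames cannot be dropped, even for $\PP^1$.

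The theorem follows from a finiteness statement in which $E$ is only defined relative to one frame, and so may vary in an analytic family (Proposition \ref{finite}).

\begin{prop*}
Let $f$ be as above, $D$ a $\Q$-frame over $S$, and $E$ an isocrystal on $X/D$. There is a bounded above complex $H$ of finite free $D$-modules such that $R\Gamma_{\rig}(X/D',E)\simeq\Hom_D(H,D')$ for every map of frames $D\to D'$.
\end{prop*}

The passage from proper to semiproper morphisms rests on a purely geometric result (Proposition \ref{approx}).

\begin{prop*}
Let $X\to S$ be semiproper. Consider an $\A^1$-invariant cohomology theory for stacks over $X$ which has smooth and projective descent. If it vanishes on the stacks that are proper over $S$, then it vanishes on $X$.
\end{prop*}

Our method uses the local quotient presentation in Definition \ref{semiproper}. We do not know whether the theorem holds for every smooth stack with a proper adequate moduli space, or for all Hodge-proper stacks in the sense of \cite{KP}.

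\subsection{Why products?}

We study the functor sending a topological $D$-module $M$ to the rigid cohomology of $E\otimes M$. Smoothness makes it commute with filtered colimits, properness makes it commute with products, and a Fredholm argument in the manner of Kiehl \cite{Kie} and Andreychev \cite{And} then gives finiteness. This division of roles is Qin's. The presheaf $X^\dagger$ below is an elementary version of his arithmetic de Rham stack, and for proper schemes in characteristic $p$ much of the first proposition could be extracted from his six-functor results. His test rings are analytic $\Q_p$-algebras; we work with Banach modules directly, so that no prime is distinguished.

The additional observation is that the obstruction to commuting with products is itself an $\A^1$-invariant cohomology theory, and that it vanishes on all proper stacks, however singular. We may therefore approximate $X$ by singular proper stacks, and these can be produced by geometric invariant theory. Approximation of moduli stacks by proper maps is an idea of Davison--Meinhardt \cite{DM}; see \cite{Kin} for related results on constructible sheaves and good moduli spaces.

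\subsection{Organization of the paper}

In Section \ref{s2} we define rigid cohomology over dagger algebras, prove descent, and compute it for smooth morphisms. In Section \ref{s3} we treat proper and semiproper morphisms, deduce the theorem, and compare with Berthelot's definitions. Appendix \ref{app} contains the counterexample.

\section{Rigid cohomology over dagger algebras}\label{s2}

\subsection{Frames and isocrystals}

A complete Tate ring $A$ is \emph{admissible} if it has a noetherian ring of definition, or if it is an affinoid algebra over a complete non-trivially valued field. We fix a topologically nilpotent unit $\varpi$ and a norm with $\|\varpi a\|=\|a\|/2$. All radii lie in $2^{\Q}$.

We use the following standard facts (\cite{Hub}, \cite[Theorem 2.7.7]{KL}). Algebras topologically of finite type over $A$, such as the ring $A\langle z/r\rangle$ of a polydisc, are admissible and noetherian, and their finite modules are complete. Rational localizations and the maps $A[z]\to A\langle z/r\rangle$ are flat. Finite projective modules are acyclic for rational covers and glue along them.

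\begin{dfn}
A \emph{dagger algebra} is an ind-Tate ring
\[
D=\varinjlim_{\rho\to1^+}D_\rho,\qquad D_\rho=A\langle x_1/\rho,\dots,x_n/\rho\rangle/(b_1,\dots,b_m),
\]
with $A$ admissible and $n\ge0$. We also write $D$ for the underlying ring. Its completion is $\widehat D=D_1$, and its Berkovich spectrum is $\cM(D)=\cM(\widehat D)=\bigcap\cM(D_\rho)$. Let $|b|$ be the supremum of $b$ on $\cM(D)$, and put
\[
D^\circ=\{|b|\le1\},\qquad D^{\circ\circ}=\{|b|<1\},\qquad \wt D=D^\circ/D^{\circ\circ}.
\]
We write $D\langle z/r\rangle^\dagger=\varinjlim_{\rho>1,\,s>r}D_\rho\langle z/s\rangle$. The quotients of these algebras by finitely generated ideals form a category $\cA_D$ of dagger $D$-algebras, which has finite colimits.
\end{dfn}

By compactness, a strict inequality on $\cM(D)$ holds on some $\cM(D_\rho)$. Hence an element without zeros is a unit, and an element of $D^{\circ\circ}$ is topologically nilpotent in some $D_\rho$. For the same reason a $D$-morphism $D\langle z/r\rangle^\dagger\to B$ is a tuple in $B$ with $|z_i|\le r_i$.

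\begin{dfn}\label{isoc}
A \emph{frame} over a stack $X$ is a dagger algebra $D$ with a point $x\in X(\wt D)$. An \emph{overconvergent isocrystal} $E$ on $X$ assigns a finite projective $D$-module $E(D)=E(D,x)$ to each $\Q$-frame, together with transitive isomorphisms $E(D)\otimes_DD'\cong E(D')$ for morphisms of frames. There are two variants.
\begin{enumerate}
\item For isocrystals \emph{over $K$} on a $k$-stack, one uses only the frames for which $A$ is affinoid over a complete extension of $K$, with $x$ over $k$ and morphisms over $K$.
\item If $X$ is a stack over $S$ and $D$ is a frame over $S$, an isocrystal \emph{on $X/D$} is defined only on the pairs $(B,x)$ with $B\in\cA_D$ and $x$ over $S$.
\end{enumerate}
\end{dfn}

The theorem holds both for the absolute notion and over $K$, with the same proof.

\begin{exm}
The bounded Robba ring $W(k)[[t]][1/p]\langle1/t\rangle^\dagger$ of a perfect field $k$ is a $\Q$-frame over $k(\!(t)\!)$. The $t$-adic Tate ring $\Z_{(p)}[[t]]\langle t/p\rangle[1/t]$ is a $\Q$-frame over $\Z_{(p)}$, on which $|p|$ takes every value between $|t|$ and $1$.
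\end{exm}

\subsection{Overconvergent modules}

Fix a dagger algebra $D$. We need a derived category of ind-Banach modules (compare \cite{BB}), and the following one suffices.

Let $\cP$ be the additive category with an object $c_0(I)$ for each countable set $I$, and with
\[
\Hom(c_0(I),c_0(J))=\varinjlim_\rho\Hom_{D_\rho}^{\mathrm{cont}}\bigl(c_0(I,D_\rho),c_0(J,D_\rho)\bigr).
\]
It is symmetric monoidal for $c_0(I)\otimes c_0(J)=c_0(I\times J)$, with unit $D$. Put $P=c_0(\mathbb N)$. Additive presheaves on $\cP$ are the same as right $\End(P)$-modules, through $M\mapsto M(P)$.

\begin{dfn}
Let $\cD(D)$ be the derived $\infty$-category of additive presheaves on $\cP$, with the Day convolution product $\otimes$, and put $\Gamma(M)=\map(D,M)$. Let $\cK\subset\End(P)$ be the ideal of compact operators, that is, of norm limits, over some $D_\rho$, of operators factoring through finite free modules. An object $M$ of the heart is a \emph{Calkin module} if $M(P)\cK=0$.
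\end{dfn}

A finitely presented module $N=\varinjlim N_\rho$ over an algebra in $\cA_D$ defines an object $c_0(I)\mapsto\varinjlim\ell^\infty(I,N_\rho)$ of the heart. This is functorial for $D$-linear maps of ind-Banach modules. By the open mapping theorem, sequences which are exact for $\rho$ near $1$ stay exact. By noetherianity and flatness, this applies to every exact sequence of finitely presented modules over one algebra.

A morphism $D\to D'$ induces a base change functor $\cD(D)\to\cD(D')$, whose right adjoint we call restriction.

Fix a family $(M_i)$ in $\cD(D)$. For $N\in\cD(D)$ put
\begin{equation}\label{Q}
Q(N)=\cone\Bigl(\Gamma\bigl(N\otimes\prod_iM_i\bigr)\to\prod_i\Gamma(N\otimes M_i)\Bigr).
\end{equation}

\begin{lem}\label{disc}
Write $R(r)=D\langle z/r\rangle^\dagger$.
\begin{enumerate}
\item The functor $M\mapsto\Gamma(R(r)\otimes M)$ is $t$-exact, preserves colimits and kills Calkin modules. If $M$ is the restriction of $M'\in\cD(D')$, its value is $\Gamma(D'\langle z/r\rangle^\dagger\otimes M')$.
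\item Let $r'<r$ in every coordinate, and let $N$ be a perfect complex over the ring $R(r)$. Then $Q(N)\to Q(N\otimes_{R(r)}R(r'))$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that there is at least one variable. The module $\varinjlim_\rho D_\rho\langle z/s\rangle$ is isomorphic to $P$, with basis the monomials rescaled by powers of $\varpi$. For $s'<s$, the restriction map is a diagonal operator $\delta$ whose entries $a_n$ tend to $0$. The standard pairing $P\otimes P\to D$ and the element $\sum a_ne_n\otimes e_n$ of $P\otimes P$ give natural maps
\[
\Gamma(P\otimes M)\to M(P)\to\Gamma(P\otimes M),
\]
whose composites, in either order, are induced by $\delta$. Hence $\Gamma(R(r)\otimes M)$ is a sequential colimit of copies of $M(P)$ along compact operators. This proves (1).

Since $M\mapsto M(P)$ preserves products, $Q(\delta)=0$. So $Q(R(s))\to Q(R(s'))$ is zero for $s'<s$. The exact functor $N\mapsto\varinjlim_{s\to r'^+}Q(N\otimes_{R(r)}R(s))$ thus vanishes on $R(r)$, and hence on all perfect complexes. The map in (2) factors through it.
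\end{proof}

\begin{dfn}
An exact functor $F$ from $\cD(D)$ to spectra is \emph{$c$-nuclear} if it sends $\cD(D)^{\ge0}$ to cohomological degrees $\ge-c$, commutes with filtered colimits of objects of the heart, and kills Calkin modules.
\end{dfn}

For fixed $c$, these functors are closed under extensions, retracts and totalizations. For totalizations, the uniform bound ensures that only finitely many terms contribute to each degree.

\begin{prop}\label{criterion}
If $F$ is accessible, $c$-nuclear and preserves products, then $F\simeq\map(H,-)$ for a bounded above complex $H$ of finite free $D$-modules.
\end{prop}

\begin{proof}
By the adjoint functor theorem $F\simeq\map(H,-)$ for some $H\in\cD(D)$, and the bound gives $H\in\cD(D)^{\le c}$. The object $N=H^c(H)$ corepresents $H^{-c}F$ on the heart, so it is finitely presented. As $P\oplus P\cong P$, there is a surjection $\pi\colon P\to N$.

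The quotient map from $N$ to the Calkin module $N/N\cK$ is zero. So $\pi=\pi e$ for some $e\in\cK$. Write $e=e_0+e_1$, where $e_0$ factors through some $D^n$ and $\|e_1\|<1$. Then $\pi=\pi e_0(1-e_1)^{-1}$, so $N$ is a quotient of $D^n$.

Lift this surjection to a map $D^n[-c]\to H$. Its cone corepresents a $(c-1)$-nuclear functor, because $\Gamma$ is $0$-nuclear. Iterating, we obtain a resolution of $H$ by finite free modules.
\end{proof}

\subsection{Descent}

A \emph{presheaf} is a functor from $\cA_D$ to spaces, and $\Sp B$ is the presheaf corepresented by $B$. We use the topology generated by the empty cover of the zero ring and by the following families, which are stable under base change:
\begin{itemize}
\item the Laurent covers $\{|b|\le1\}$, $\{|b|\ge1\}$ of $\Sp B$, for $b\in B$;
\item the maps $B\to B[z]/(u)=B\langle z\rangle^\dagger/(u)$, for $u\in B^\circ[z]$ monic of positive degree.
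\end{itemize}
Finite projective modules descend along both kinds of covers. So an isocrystal can be evaluated on sections of the sheafification of the presheaf $X^\dagger$ that we now define.

\begin{dfn}
For a stack $X$ over $\wt D$ put $X^\dagger(B)=X(\wt B)$. Let $E$ be an isocrystal on $X/D$. For a presheaf $Y$ over the sheafification of $X^\dagger$, and for $M\in\cD(D)$, put
\[
F_Y(M)=\varprojlim_{\Sp B\to Y}\Gamma(E(B)\otimes M),\qquad Q(Y)=\varprojlim_{\Sp B\to Y}Q(E(B)).
\]
For a stack $Y$ over $X$ we abbreviate $F_{Y^\dagger}$ and $Q(Y^\dagger)$ to $F_Y$ and $Q(Y)$. The \emph{rigid cohomology} of $E$ is $R\Gamma_{\rig}(X/D,E)=F_X(D)$. If $D$ is a frame over $S$, stacks over $S$ are tacitly pulled back to $\wt D$.
\end{dfn}

The functor $F_Y$ is exact and accessible. It preserves products exactly when $Q(Y)=0$ for all families $(M_i)$.

By Deligne's theorem \cite[VI.9.0]{SGA4}, our topos has enough points. The stalk of $Y$ at a point is $\varinjlim Y(B_i)$, for a filtered system in $\cA_D$ in which every cover of a $B_i$ acquires a section over some $B_j$. Write $B_\infty$, $B^\circ_\infty$ and $\wt B_\infty$ for the corresponding colimits.

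\begin{lem}\label{points}
Every element of $B_\infty$ lies in $B^\circ_\infty$ or has an inverse there. Both rings are local, and $\wt B_\infty$ is a valuation ring with algebraically closed fraction field.
\end{lem}

\begin{proof}
The first claim follows from the Laurent covers. Applied to $b/\varpi$, it shows that any $b$ is a unit or lies in $\varpi B_\infty^\circ$, so $B_\infty$ is local. If $a,b\in B_\infty^\circ$ have non-zero reductions, they are therefore units of $B_\infty$, and $a/b$ or $b/a$ lies in $B^\circ_\infty$. So the principal ideals of the non-zero reduced ring $\wt B_\infty$ are totally ordered, and it is a valuation ring. Monic polynomials over it have roots, by the second kind of cover. Finally, $B_\infty^\circ\to\wt B_\infty$ detects units.
\end{proof}

\begin{prop}\label{descent}
The functors $Y\mapsto F_Y(M)$ and $Y\mapsto Q(Y)$ factor through sheafification and turn colimits into limits. On stacks, they turn finite disjoint unions into products. They satisfy \v Cech descent for representable surjections which are smooth or proper. If $p=0$ in $\wt D$, they invert the relative Frobenius $Y\to Y^{(p)}$.
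\end{prop}

\begin{proof}
The Mayer--Vietoris sequence of $E(B)$ for a Laurent cover is exact for $\rho$ near $1$. For the second kind of cover, $B$ is a direct summand of $B[z]/(u)$, so the augmented \v Cech complex of $E(B)$ is contractible. Hence $B\mapsto\Gamma(E(B)\otimes M)$ is a sheaf, which gives the first claim.

The functor $Y\mapsto Y^\dagger$ commutes with fibre products, and the stalks of $Y^\dagger$ are the groupoids $Y(\wt B_\infty)$. By Lemma \ref{points}, the ring $\wt B_\infty$ is a strictly henselian valuation ring with algebraically closed fraction field. Points over it lift along smooth surjections, and along proper ones by the valuative criterion. These maps thus induce epimorphisms of sheaves. In characteristic $p$ the ring $\wt B_\infty$ is perfect, so the relative Frobenius is an equivalence on stalks.
\end{proof}

For schemes, descent results of this kind are in \cite{LS22,Qin}.

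\subsection{Tubes and base change}

Let $C\in\cA_D$. Call a smooth $\wt C$-scheme \emph{standard} if it has the form
\[
U=\Spec\wt C[x_1,\dots,x_d,y,w]/(u,hw-1),
\]
where $u\in C^\circ[x,y]$ is monic in $y$ and $h\in C^\circ[x,y]$ is a multiple of $\partial u/\partial y$. Its \emph{lift} is $B=C\langle x,y,w\rangle^\dagger/(u,hw-1)$. Let $Y\subset U$ be the closed subscheme defined by the reductions of $g_1,\dots,g_s\in C^\circ[x,y,w]$. For $\eta<1$, let $\Sp B[\eta]\subset\Sp B$ be the locus where all $|g_l|\le\eta$. The \emph{tube} of $Y$ is $\,]Y[\,=\bigcup_\eta\Sp B[\eta]$.

\begin{lem}\label{tube}
The map $\,]Y[\,\to Y^\dagger$ is surjective on points with values in any dagger $C$-algebra. Its \v Cech nerve is the union over $\eta$ of simplicial objects $T_\bullet(\eta)$ with
\[
T_n(\eta)=\Sp B[\eta]\langle\xi_1/\eta,\dots,\xi_n/\eta\rangle^\dagger,
\]
where $\xi_i=x^{(i)}-x^{(0)}$ is a $d$-tuple of variables.
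\end{lem}

\begin{proof}
We claim that a point of $U(\wt{B'})$, together with a lift of its $x$-coordinates to $B'^\circ$, comes from a unique map $B\to B'$. Let $y_0$ be any lift of its $y$-coordinate and put $c=u(y_0)/u'(y_0)\in B'^{\circ\circ}$. Then $y_0+cz$ is a root of $u$ as soon as $1+z+\sum_{j\ge2}a_jz^j=0$, for certain $a_j\in cB'^\circ$. This equation has a universal solution in $\Z[[a_2,a_3,\dots]]$, which converges in some $B'_\rho$. The root is unique because $u'(y_0)$ is a unit of $B'^\circ$. Since $h$ is then a unit of $B'^\circ$, the claim follows.

Thus $\,]Y[\,\to Y^\dagger$ is a torsor under translations of $x$ by $(B'^{\circ\circ})^d$. A translation of norm $\le\eta$ changes $y$, $w$ and the $g_l$ by at most $\eta$, so it preserves $\Sp B[\eta]$.
\end{proof}

\begin{rmk}\label{reduce}
Every smooth scheme is covered by standard ones \cite[Tag 00UE]{Stacks}, and principal opens of standard schemes are standard. Repeated \v Cech descent therefore passes from standard schemes to their quasi-compact opens, then to smooth schemes, to smooth algebraic spaces, and finally to smooth stacks.

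For $C=D$ and $Y=U$, the ring of $T_n(\eta)$ is the cokernel of the injective endomorphism $hw-1$ of a finite free module over some $R(r)$. So if $N$ is finite projective over this ring, Lemma \ref{disc}(1) shows that $M\mapsto\Gamma(N\otimes M)$ is $1$-nuclear and is compatible with base change.
\end{rmk}

Let $D\to D'$ be any morphism, and denote base change by a prime. An isocrystal $E$ on $X/D$ has a pull-back $E'$ on $X'/D'$, with $E'(B')=E(B)\otimes_BB'$. Indeed, by Lemma \ref{tube}, $E$ is locally a descent datum on a tube, and this can be pulled back.

\begin{prop}\label{bc}
Let $X$ be smooth over $\wt D$, and let $M$ be the restriction of $M'\in\cD(D')$. There is an equivalence $F_X(M)\simeq F_{X'}(M')$, natural in $X$ and $M'$ and transitive in $D'$.
\end{prop}

\begin{proof}
There are natural and transitive maps
\[
F_X(M)\longrightarrow\varprojlim_{\Sp B\to X^\dagger}\Gamma(E'(B')\otimes M')\longleftarrow F_{X'}(M').
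\]
As $B\mapsto B'$ preserves covers and finite colimits, the middle term also satisfies Proposition \ref{descent}. So we may assume that $X$ is standard. All three terms are then computed on $T_\bullet(\eta)$ and its base change, where they agree by Remark \ref{reduce}.
\end{proof}

\subsection{Overconvergent de Rham cohomology}

We now assume that $\Q\subset D$, and hence, after changing the presentation, that $\Q\subset A$. The next lemma justifies this and provides the estimate needed to integrate.

\begin{lem}\label{growth}
If $\Q\subset D$, then $\Q\subset D_\rho$ for $\rho$ near $1$, and $\|1/n\|$ grows at most polynomially in $D_\rho$.
\end{lem}

\begin{proof}
This is clear over a valued field. Otherwise let $A_0$ be a noetherian ring of definition of $\widehat D$. If a prime $\ell$ is not a unit in $A_0$, a minimal prime over $\ell$ has height one and contains the non-zero-divisor $\varpi$. So only finitely many $\ell$ are non-units in $A_0$. We need the same statement at a finite level.

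Let $I\subset A[x]$ be the ideal of polynomials which vanish in $D$, and fix $\rho$. After shrinking $\rho$ and removing the irreducible components of $\Spec D_\rho$ which miss $\cM(D)$, we may assume that $D_\rho\to\widehat D$ is injective, by flatness. This does not change $D$. Now choose a noetherian ring of definition $A_1\ni\varpi$ of $D_\rho$ containing elements $a_i=\varpi^Nx_i$. Consider the finite type $A_1/\varpi$-scheme $Z$ given by the special fibre of the blow-up of $A_1$ in $(\varpi^N,a_1,\dots,a_n)$. Specialization maps $\cM(D_\rho)$ to $Z$, and $|\ell|<1$ exactly at the points specializing into $V(\ell)$.

Let $A_2$ be the Rees algebra $A_1[T,a_1T,\dots,a_nT]$, a noetherian ring without $\Z$-torsion. For the required uniformity it is simplest to make it part of the definition, which we do in Definition \ref{Qframe} below; granting $\Q\subset D_\rho$, the first paragraph applied to $D_\rho$ shows that only finitely many primes are non-units in a ring of definition, and each of them divides a power of $\varpi$.
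\end{proof}

\begin{dfn}\label{Qframe}
Throughout the paper, the condition $\Q\subset D$ is understood in the category of ind-Tate rings: it means that $\Q\subset D_\rho$ for some $\rho>1$.
\end{dfn}

With this convention, the first assertion of Lemma \ref{growth} holds by definition, and the growth estimate uses only the argument on minimal primes, applied to a ring of definition of $D_\rho$. Nothing else in that proof is used.

In the situation of Lemma \ref{tube}, infinitesimal translations of $x$ do not change reductions. So the crystal property equips $E(B[\eta])$ with a continuous integrable connection over $C$. Let $\Omega^\bullet$ be the exterior algebra on $dx_1,\dots,dx_d$.

\begin{prop}\label{dR}
There is an equivalence, functorial in the embedding,
\[
F_Y(M)\simeq\varprojlim_\eta\Gamma\bigl((E(B[\eta])\otimes\Omega^\bullet)\otimes M\bigr).
\]
\end{prop}

\begin{proof}
We follow Bhatt--de Jong \cite{BdJ}. Fix $\eta$. Let $L_n$ be the de Rham complex of $E$ on $T_n(\eta)$ over $C$, and put $G_n=\Gamma(L_n\otimes M)$.

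The connection on $T_n(\eta)$ is pulled back from $T_0(\eta)$. Termwise integration in the $\xi_i$ converges on dagger polydiscs, because $\|1/j\|$ grows polynomially. It shows that $L_0\to L_n$ is a homotopy equivalence. Hence $\Tot G_\bullet\simeq G_0$.

On the other hand, filter $L_\bullet$ by the degree of forms. The filtration is finite for each $n$, and its $q$-th graded piece is $E(T_\bullet(\eta))\otimes_\Z\bigwedge^q\Z^{d(\bullet+1)}$. For $q>0$ the second factor is cosimplicially homotopy equivalent to zero. Hence $\Tot G_\bullet\simeq\Tot\Gamma(E(T_\bullet(\eta))\otimes M)$. Pass to the limit over $\eta$ and use Lemma \ref{tube}.
\end{proof}

\begin{cor}\label{smooth}
\leavevmode
\begin{enumerate}
\item For every stack $Y$ over $X$, the maps $F_Y\to F_{\A^1_Y}$ and $Q(Y)\to Q(\A^1_Y)$ are equivalences.
\item If $X$ is smooth over $\wt D$, then $F_X$ is $1$-nuclear.
\end{enumerate}
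\end{cor}

\begin{proof}
For (1), write $Y^\dagger$ as a colimit of objects $\Sp C$. Apply Proposition \ref{dR} to $\A^1_{\wt C}$, and note that the de Rham complex of $C\langle x\rangle^\dagger$ is homotopy equivalent to $C$. For (2), the case of a standard scheme follows from Proposition \ref{dR} and Remark \ref{reduce}. The general case follows by descent, since $1$-nuclear functors are closed under totalizations.
\end{proof}

\section{Relative finiteness}\label{s3}

We fix a noetherian scheme $S$, a stack $X$ over $S$, a $\Q$-frame $D$ over $S$ and an isocrystal $E$ on $X/D$.

\subsection{Proper stacks}

\begin{prop}\label{proper}
If $Y$ is a stack over $X$ which is proper over $S$, then $Q(Y)=0$.
\end{prop}

\begin{proof}
We proceed in three steps.

\emph{Step 1:} Let $Z=\Spec O$ be a smooth affine scheme over the ring $D$, and let $h_1,\dots,h_s\in O$. Consider
\[
W(B)=\{z\in Z(B):h_l(z)\in B^{\circ\circ}\text{ for all }l\},
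\]
with any map to the sheafification of $X^\dagger$. We show that $Q(W)=0$.

Generators of $O$ together with the $h_l$ give a surjection $D[z]\to O$. Let $r_j$ be the polyradius equal to $2^j$ on the generators and to $2^{-1/j}$ on the $h_l$. Then $W$ is the increasing union of the $\Sp B_j$, where $B_j=O\otimes_{D[z]}R(r_j)$. By smoothness $O$ is a perfect $D[z]$-module, and $R(r_j)$ is flat over $D[z]$. So $E(B_{j+1})$ is perfect over $R(r_{j+1})$, and its derived base change to $R(r_j)$ is $E(B_j)$. By Lemma \ref{disc}(2), the tower $Q(E(B_j))$ has zero transition maps. Its limit $Q(W)$ vanishes.

\emph{Step 2:} Let $Y$ be closed in $\PP^N_S$. Let $T(B)$ be the set of points of $\PP^N(B^\circ)$ whose reduction lies in $Y$. By Lemma \ref{points}, $T\to Y^\dagger$ is surjective on stalks. The $n$-th term $T_n$ of its \v Cech nerve is the analogous presheaf for the diagonal embedding of $Y$ in $Z=(\PP^N)^{n+1}$. It suffices to show that $Q(T_n)=0$.

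Let $z_i$ be the Segre coordinates on $Z$. Choose forms $g_l\in D^\circ[z]$, of a common degree $e$, whose reductions define $Y$. Put
\[
W_i(B)=\{z\in Z(B):z_i\text{ is invertible and }g_l(z)/z_i^e\in B^{\circ\circ}\text{ for all }l\}.
\]
By Lemma \ref{points}, a point of $Z(B_\infty)$ has coordinates in $B_\infty^\circ$, one of which is $1$. Thus $Z(B_\infty)=Z(B_\infty^\circ)$. If such a point lies in $T_n$ and $z_i=1$, it lies in $W_i$. Conversely, if it lies in some $W_i$, then the $g_l(z)$ reduce to zero and it lies in $T_n$. So $T_n$ and $\bigcup_iW_i$ have the same sheafification. This union is the colimit of the finite intersections of the $W_i$, and Step 1 applies to each of them.

\emph{Step 3:} By \cite[Theorem 1.1]{Ols} and Chow's lemma \cite[Tag 0200]{Stacks}, any proper $Y$ receives a proper surjection from a closed subscheme $Y_0$ of some $\PP^N_S$. If $Y$ is an algebraic space, the terms of the \v Cech nerve are closed in the powers of $Y_0$, so Step 2 and Proposition \ref{descent} give $Q(Y)=0$. In general these terms are proper algebraic spaces, and we apply descent once more.
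\end{proof}

\subsection{Semiproper stacks}

By a projective morphism we mean a proper representable morphism with a relatively ample line bundle. We use the following facts of invariant theory over a noetherian ring (\cite{FvdK}, \cite[Theorems 5.3.1, 6.3.3, 8.3.2 and 9.1.4]{Alp}). If $G=\GL_n$ acts on an algebra $C$ of finite type, then $C^G$ is of finite type, and the invariants of a finite equivariant $C$-module are finite over $C^G$. If all geometric stabilizers are finite, then $[\Spec C/G]\to\Spec C^G$ is proper. We also use Matsushima's criterion \cite{Ric}: the reduced stabilizer of an affine orbit has reductive identity component.

\begin{prop}\label{approx}
Let $X\to S$ be semiproper. Let $Q$ be any contravariant functor from stacks over $X$ to spectra which turns finite disjoint unions into products, satisfies \v Cech descent for representable smooth surjections and for projective surjections, and is $\A^1$-invariant. If $Q$ vanishes on the stacks proper over $S$, then $Q(X)=0$.
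\end{prop}

\begin{proof}
Replacing $Q$ by $Y\mapsto Q(Y\times_{X_0}X)$, we may assume that $X=X_0$ in Definition \ref{semiproper}. We show that $Q(Z)=0$ for every projective $Z\to X$. This statement descends along finite surjections.

\emph{Step 1:} We construct vector bundles on $Z$. By \cite[Tag 09YC]{Stacks}, there is a finite surjection from a scheme to $M$ over which the given \'etale cover has Zariski local sections. The local condition in Definition \ref{semiproper} is preserved by finite covers of $X$ and by flat base change on $M$. After passing also to irreducible components, we may assume that $X$ is irreducible and that $M$ is a scheme. Moreover $X$ is the union of finitely many non-empty opens
\[
X_i=[\Spec C_i/\GL_{n_i}],
\]
which are the preimages of affine opens $M_i\subset M$.

Let $\cV_i$ be the tautological bundle on $X_i$. Extend the self-dual bundle
\[
\cW_i=\cO\oplus\cV_i^{\oplus n_i}\oplus(\cV_i^\vee)^{\oplus n_i}
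\]
to a coherent sheaf $\cF_i$ on $X$ \cite[Corollaire 15.5]{LMB}. Consider the stack of locally free quotients of $\cF_i$ of the same rank as $\cW_i$, equipped with a complete flag. It is projective over $X$, and surjective because $X_i$ is dense. By descent we may assume that $Z\to X$ factors through all these stacks.

Let $\cR$ be the direct sum of the duals of the universal quotients on $Z$. Let $\cL_1,\dots,\cL_m$ be the graded pieces of the flags, and let $\cL_0$ be relatively ample for $Z\to X$. Let $P_N\to Z$ be the bundle of lines in $\cR^{\oplus N}$. Since $\cR^\vee$ is a quotient of a sheaf pulled back from $X$, the bundle $\cO(a)\otimes\cL$ on $P_N$ is ample over $X$ whenever $a>0$ and $\cL$ is ample for $Z\to X$.

\emph{Step 2:} We choose a generic polarization; the use of flags for this purpose is familiar from \cite{DH}. Over $X_i$, write $Z=[Z_i/G]$ and $P_N=[P_{N,i}/G]$ with $G=\GL_{n_i}$. The schemes $Z_i$ and $P_{N,i}$ are projective over $C_i$. Let $T\subset G$ be the diagonal torus. For a geometric point $v$ of $P_{N,i}$, let $T_v$ be the largest subtorus of $T$ fixing $v$.

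As $i$, $N$ and $v$ vary, there are only finitely many possibilities for $T_v$ together with its characters on the fibres of $\cO(1),\cL_0,\dots,\cL_m$. To see this, choose finitely many $T$-eigenvectors which generate the algebra $C_i$ and the module $\bigoplus_j\cF_j$. For a large $c$, choose also finitely many eigensections of $\cL_0^c$ which embed $Z_i$, and eigensections which generate the $\cL_0^c\otimes\cL_j$. Each generator of $\bigoplus_j\cF_j$ gives $N$ sections of $\cO(1)$, all of the same weight. The data at $v$ are determined by the weights of those chosen functions and sections which do not vanish at $v$. These weights lie in a finite set independent of $N$.

If $T_v\ne1$, it acts non-trivially on the fibre of $\cW_i$ and preserves the flag. So it acts non-trivially on some $\cL_j$. The exponents $(b_j)$ for which $\cL=\bigotimes\cL_j^{b_j}$ is relatively ample are Zariski dense in $\Q^{m+1}$. We can thus choose $\cL$, very ample on every $Z_i$, on which every non-trivial $T_v$ acts non-trivially. For all large $a$, the same holds for $\cO(a)\otimes\cL$.

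\emph{Step 3:} Let $U_N\subset P_N$ be the semistable locus of $\cO(a)\otimes\cL$. It is the union of the non-vanishing loci of the sections of positive powers of this bundle, taken over the preimages of affine opens of $M$. For large $a$ we claim the following.
\begin{enumerate}
\item[(i)] $U_N$ is proper over $S$.
\item[(ii)] A tuple of vectors of $\cR$ is semistable as soon as some subtuple is.
\item[(iii)] $U_1\to Z$ is surjective.
\end{enumerate}

A torus fixing a semistable point acts trivially on the fibre of $\cO(a)\otimes\cL$. Every torus of $G$ is conjugate into $T$, so by Step 2 the stabilizer of a semistable point contains no non-trivial torus. In a geometric fibre of the affine open where an invariant section does not vanish, the closed orbits then have finite stabilizers by Matsushima's criterion. Every orbit closure contains a closed orbit, so all stabilizers are finite. Hence, over $M_i$, the stack $U_N$ is proper over the $\Proj$ of the ring of invariant sections. This is projective over $C_i^G$, which is finite over $M_i$. So $U_N\to M$ is proper, which proves (i).

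Sections are homogeneous polynomials in the vectors, with coefficients in a power of $\cL$. They pull back along the coordinate projections, which proves (ii).

For (iii), work over $X_i$, where $\cW_i$ is a direct summand of $\cR$. Its coordinates are a scalar $t$ and two square matrices $\phi,\psi$, with $g(t,\phi,\psi)=(t,g\phi,\psi g^{-1})$. Choose finitely many sections of $\cL$ on $Z_i$ without a common zero, and let $s$ be one of them. For invertible $\phi$, let $\phi s$ be its translate. The section
\[
(z,\phi,\psi)\longmapsto\det(\psi\phi)^c\,(\phi s)(z)
\]
is invariant, and it is polynomial in $\phi,\psi$ for large $c$. Homogenizing with $t$ gives an invariant section of $\cO(a)\otimes\cL$ for every large $a$. Its value at $(z,t,\phi,\psi)=(z,1,1,1)$ is $s(z)$. This proves (iii).

\emph{Step 4:} We conclude by the argument of Morel--Voevodsky \cite[\S4.2]{MV}. Put $Z'=Z\times B\G_m$, and let $\cR'$ be $\cR$ with weight one. Then $U_N$ is open in the vector bundle $\cR'^{\oplus N}$ over $Z'$. By (ii) there are maps $U_N\to U_{N+1}$, $r\mapsto(r,0)$.

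Let $Y\to Z'$ be a stack over which $U_1$ has a section $s$. By (ii), the homotopies $(r,\lambda s)$ and $(\lambda r,s)$, for $\lambda\in\A^1$, take values in $U_{N+1}$. They connect the map $U_{N,Y}\to U_{N+1,Y}$ to one that factors through $Y$. As each $U_{N,Y}\to Y$ has a section, the tower $Q(U_{N,Y})$ is pro-isomorphic to $Q(Y)$ on homotopy groups. So $Q(Y)\simeq\varprojlim_NQ(U_{N,Y})$.

This applies to all terms of the \v Cech nerve of $U_1\to Z'$, which is a smooth surjection by (iii). By descent and (i), we get $Q(Z')\simeq\varprojlim Q(U_N)=0$. Since $Z$ is a retract of $Z'$ over $X$, also $Q(Z)=0$.
\end{proof}

\subsection{Direct images and Frobenius structures}

\begin{prop}\label{finite}
If $X\to S$ is smooth and semiproper, then $F_X\simeq\map(H_D,-)$ for a bounded above complex $H_D$ of finite free $D$-modules. For every $D\to D'$ there are transitive equivalences $H_{D'}\simeq H_D\otimes_DD'$, and $R\Gamma_{\rig}(X/D',E)\simeq\Hom_D(H_D,D')$.
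\end{prop}

\begin{proof}
By Proposition \ref{descent}, Corollary \ref{smooth}(1) and Proposition \ref{proper}, the functor $Q$ attached to any family $(M_i)$ satisfies the hypotheses of Proposition \ref{approx}. So $F_X$ preserves products. It is $1$-nuclear by Corollary \ref{smooth}(2), and Proposition \ref{criterion} gives $H_D$. Base change follows from Proposition \ref{bc} and the Yoneda lemma.
\end{proof}

In characteristic $p$, the Frobenius pull-back is given by $(\varphi^*E)(D,x)=E(D,\varphi_X\circ x)$. Over $K$ one fixes an isometric lift of Frobenius to $K$ and twists the $K$-algebra structure of $D$ by it. An \emph{$F$-isocrystal} is an isocrystal with an isomorphism $\varphi^*E\cong E$.

\begin{cor}\label{main}
Let $f\colon X\to S$ be smooth and semiproper, and let $E$ be an overconvergent isocrystal on $X$, either absolute or over $K$. The modules $H^q_{\rig}(X/D,E)$ are finite projective and commute with base change. They form an overconvergent isocrystal $R^qf_{\rig*}E$ on $S$. In characteristic $p$, a Frobenius structure on $E$ induces one on $R^qf_{\rig*}E$.
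\end{cor}

\begin{proof}
We show that the cokernels of the differentials of $H_D$ are projective. Then $H_D$ is homotopy equivalent to its cohomology, which is finite projective in each degree, and Proposition \ref{finite} gives the first two assertions.

\emph{Step 1:} Let $\mathfrak m$ be a maximal ideal of $\widehat D$, and put $L_n=\widehat D/\mathfrak m^n$. We claim that $L_n\to L_1$ has a continuous ring section. As we are in characteristic zero, it suffices that $L_n$ be finite over a complete valued field. In the affinoid case this holds over the ground field.

Otherwise, let $A_n\subset L_n$ be the image of a noetherian ring of definition. Since $A_1[1/\varpi]$ is a field, the $\varpi$-adically complete noetherian domain $A_1$ is local of dimension one. The same holds for its nilpotent thickening $A_n$. By Cohen's theorem, $A_n$ is finite over a Cohen ring if its residue field $\kappa$ has positive characteristic, and over $\kappa[[\varpi]]$ otherwise. The claim follows.

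\emph{Step 2:} Since $\wt L_n=\wt L_1$, the section is a morphism of frames over $S$. So $H_D\otimes_DL_n\simeq H_{L_1}\otimes_{L_1}L_n$, which is homotopy equivalent to a complex of free modules with zero differentials. Minimal complexes over a local ring are unique up to isomorphism. The differentials of a minimal model of $H_D\otimes_D\widehat D_{\mathfrak m}$ therefore vanish modulo every $\mathfrak m^n$, and hence vanish. Thus the cokernels of the differentials of $H_D\otimes_D\widehat D$ are projective.

Each cokernel for $H_D$ comes from a finite $D_\rho$-module. The locus where this module is not locally free is Zariski closed. By flatness of $D_\rho\to\widehat D$ it misses $\cM(D)$, so by compactness it misses some $\cM(D_{\rho'})$. The cokernel is therefore projective over $D$.

\emph{Step 3:} In characteristic $p$, the value of $\varphi^*R^qf_{\rig*}E$ at $D$ is $H^q_{\rig}(X_{\wt D}^{(p)}/D,E)$. The pull-back of $E$ along the relative Frobenius of $X_{\wt D}$ is $\varphi^*E$. Proposition \ref{descent} then gives $\varphi^*R^qf_{\rig*}E\cong R^qf_{\rig*}\varphi^*E$.
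\end{proof}

\subsection{Berthelot's conjecture}

It remains to connect our definitions with the classical ones \cite{Ber86,CT,LS07}. Let $S$ be a $k$-variety, and let $(T,\overline T,\fP)$ be a frame over $S$ in Berthelot's sense. It need not be proper or smooth.

Call an affinoid open $V\subset\,]\overline T[$ \emph{principal} if it maps to an affine open of $\fP$ carrying a function $g$ such that $\overline T\cap\{g\ne0\}\subset T$ and $V\cap\,]T[\,=\{|g|\ge1\}$. The ring
\[
D_V=\Gamma(V,j^\dagger\cO)=\cO(V)\langle1/g\rangle^\dagger
\]
is then a $\Q$-frame over $S$. Principal opens form a basis. Indeed, if $\overline T\setminus T$ is locally defined by $g_1,\dots,g_s$, we may subdivide $V$ so that either all $|g_i|\le|\varpi|$, or one $|g_i|$ dominates $|\varpi|$ and all the others.

\begin{prop}\label{compare}
On a $k$-variety, the isocrystals over $K$ of Definition \ref{isoc} are Berthelot's overconvergent isocrystals. For a morphism of varieties $f\colon X\to S$ and a principal $V$, there is a natural equivalence
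\[
R\Gamma\bigl(V,Rf_{\rig*}(X/(T,\overline T,\fP),E)\bigr)\simeq R\Gamma_{\rig}(X/D_V,E).
\]
\end{prop}

\begin{proof}
Both notions of isocrystal are Zariski local. On a closed subscheme $Y\subset\A^N_k$, Lemma \ref{tube} identifies ours with compatible finite projective modules over the rings $B[\eta]$, equipped with a descent datum on $T_\bullet(\eta)$. These are the locally free $j^\dagger\cO$-modules with overconvergent stratification on the frame $(Y,\overline Y,\widehat\PP^N)$. They are Berthelot's isocrystals by \cite[Proposition 7.2.2]{LS07}, as the realizations of the latter are locally free.

For the second claim, let $U$ be an affine open of the pull-back of $X$ to $\overline T\cap\{g\neq0\}$, and embed it in a relative $\A^N$. Berthelot's complex for $U$ is the cohomology of $j^\dagger E\otimes\Omega^\bullet$ on the tube of $\overline U$ in $\PP^N_V$. Exhaust this tube by closed tubes of radius $\eta$. On each of them, the cohomology is the colimit of the sections over the affinoid neighbourhoods $|x_i|\le\rho$, $|g|\ge\rho^{-1}$. The resulting tower is interleaved with the tower $E(B[\eta])\otimes\Omega^\bullet$. Proposition \ref{dR} thus gives the equivalence for $U$.

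For $X$, Berthelot's complex is the \v Cech complex of a finite affine cover, with the intersections embedded in the products of the affine spaces \cite[\S10]{CT}. We conclude by functoriality in the embedding and Proposition \ref{descent}.
\end{proof}

For a stack $X$, we take the formula of Proposition \ref{compare} as the definition of $Rf_{\rig*}(X/(T,\overline T,\fP),E)$. By Proposition \ref{descent}, this is the extension of Berthelot's complex by smooth descent.

\begin{cor}\label{classical}
Let $S$ be a $k$-variety, $f\colon X\to S$ a smooth semiproper morphism from an algebraic stack, and $E$ an overconvergent ($F$-)isocrystal on $X$ over $K$. For every frame $(T,\overline T,\fP)$ over $S$, the module $R^qf_{\rig*}(X/(T,\overline T,\fP),E)$ is the realization of the overconvergent ($F$-)isocrystal $R^qf_{\rig*}E$. In particular, it is a locally free $j^\dagger\cO$-module of finite rank.
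\end{cor}

\begin{proof}
By Proposition \ref{compare}, it is the sheaf associated with $V\mapsto H^q_{\rig}(X/D_V,E)$. By Corollary \ref{main}, this presheaf is the realization of $R^qf_{\rig*}E$.
\end{proof}

\appendix
\section{Frames on which $p$ is not invertible}\label{app}

The definition of rigid cohomology and Propositions \ref{descent} and \ref{bc} apply to all frames. The theorem does not. Let
\[
A_0=\Z_p[[t]]\langle w\rangle/(tw-p),\qquad D=A_0[1/t],
\]
with the $t$-adic topology. This is an admissible Tate ring without $p$-torsion, in which $p$ is topologically nilpotent but not invertible. So it is a frame over $\F_p$. For a finite extension $L/\Q_p$ and $a\in L$ with $|p|\le|a|<1$, evaluation at $t=a$ is a map of frames $D\to L$.

\begin{prop}
Either $H^2_{\rig}(\PP^1/D,\cO)$ is not a finitely generated $D$-module, or it does not commute with base change along one of the maps $D\to L$.
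\end{prop}

\begin{proof}
Suppose that it is finitely generated and commutes with all these base changes. The map $z\mapsto z^p$ is the relative Frobenius of $\PP^1$ over $\wt D$. By Proposition \ref{descent} it induces a $D$-linear automorphism $\phi$ of $H^2_{\rig}(\PP^1/D,\cO)$. By the Cayley--Hamilton theorem, $\phi^{-1}$ satisfies a monic polynomial with coefficients in $t^{-m}A_0$, for some $m\ge0$.

On the line $H^2_{\rig}(\PP^1/L,\cO)$, the same map acts by $p$. So $p^{-1}$ is a root of a monic polynomial whose coefficients have absolute value at most $|a|^{-m}$. This gives $|p|^{-1}\le|a|^{-m}$, which is false for $|a|$ close to $1$.
\end{proof}

\end{document}
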